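\documentclass[11pt]{article}

\usepackage{fullpage}
\usepackage[leqno]{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}

\newcommand{\ex}{\mathsf{ex}}
\newcommand{\TE}{\mathsf{TE}}
\newcommand{\val}{\mathsf{val}}
\newcommand{\gain}{\mathsf{gain}}
\newcommand{\TC}{\mathsf{TC}}
\newcommand{\Ent}{\mathbb{H}}
\newcommand{\MI}{\mathbb{I}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\ge}{\geqslant}
\renewcommand{\le}{\leqslant}

\newtheorem{thm}{Theorem}[section]
\newtheorem{la}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{claim}[thm]{Claim}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}

\begin{document}

\title{The Tur\'an Exponent of a Single Hypergraph:\\ Irrationality and Undecidability}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The {\em Tur\'an exponent} of a $k$-uniform hypergraph $H$ is the number $\alpha$ such that the largest $H$-free hypergraph on $n$ vertices has $n^{\alpha+o(1)}$ edges. We show that for every $k\ge 7$ this exponent can be irrational, and in fact algebraic of any prescribed degree. We also show that no algorithm decides whether it equals a given rational number. Both results concern one forbidden $k$-partite hypergraph, so the first refutes the hypergraph analogue of the Erd\H{o}s--Simonovits conjecture that every bipartite graph has a rational exponent. The proofs identify certain Tur\'an exponents with domination exponents of the kind introduced by Kopparty and Rossman, and compute the latter exactly by the entropy method.
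\end{abstract}

\tableofcontents

\section{Introduction}

A graph on $n$ vertices with no $4$-cycle has $O(n^{3/2})$ edges~\cite{KST}, and projective planes show that the exponent $3/2$ cannot be lowered. One can look for the corresponding exponent whenever a graph or hypergraph is forbidden. What kind of number is it, and is there a procedure that finds it? This paper shows that for hypergraphs the exponent need not be rational, and that there is no procedure for determining it exactly.

A {\em $k$-graph} is a $k$-uniform hypergraph. For a $k$-graph $H$, let $\ex(n,H)$ be the largest number of edges in a $k$-graph on $n$ vertices with no subgraph isomorphic to $H$. The {\em Tur\'an exponent} of $H$ is
\[
  \TE(H)=\lim_{n\to\infty}\frac{\log \ex(n,H)}{\log n},
\]
when the limit exists. It equals $k$ unless $H$ is $k$-partite, in which case $\ex(n,H)=O(n^{k-c})$ for some $c>0$ by a theorem of Erd\H{o}s~\cite{Erdos}. Erd\H{o}s and Simonovits conjectured that for every bipartite graph $H$ there is a rational $\alpha$ such that $\ex(n,H)/n^\alpha$ has a positive limit (see \cite[Conjecture~1.6]{FS}). For hypergraphs, factors of the form $n^{o(1)}$ are known to be unavoidable~\cite{RS,FG}. What remains of the conjecture in that setting is the assertion that $\TE(H)$ is rational.

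A second motivation comes from the study of relations between subgraph counts. Kopparty and Rossman~\cite{KR} asked what the number of copies of one graph implies about the number of copies of another, and whether the optimal exponent in such a relation can be computed. For homomorphism counts this exponent is their {\em homomorphism domination exponent}. They showed that for a large class of pairs it is the value of a finite linear program, and so is rational and computable. The Tur\'an problem is the extreme instance of their opening question, in which the first count is zero and the second is the number of edges. Homomorphism counts do not capture it directly, since a $k$-partite $H$ maps homomorphically onto any edge.

Our objective is to build a class of hypergraphs whose Tur\'an exponents are nevertheless determined exactly by domination exponents, and to show that this class can encode arbitrary systems of functional dependencies.

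\subsection{Overview of Results}

A system $\Phi$ of functional dependencies on $m$ variables has a {\em value} $\val(\Phi)$, the supremum of $\log_q|R|$ over all relations $R\subseteq[q]^m$ that satisfy it. For any $k\ge7$ we turn $\Phi$, by an algorithm, into a single $k$-partite $k$-graph $H$ and positive integers $A,B$ such that
\[
  \TE(H)=k-\frac{\kappa}{A\kappa+B},\qquad\text{where }\kappa=3m-1-\val(\Phi).
\]
The uniformity does not depend on $m$. We draw two consequences, for each $k\ge7$.
\begin{itemize}
\item For every $d\ge2$ there is a $k$-graph whose Tur\'an exponent is an algebraic number of degree $d$. For instance, there is a $7$-graph $H$ with $\TE(H)\in\mathbb{Q}(\sqrt5)\setminus\mathbb{Q}$.
\item No algorithm decides, given a $k$-graph $H$ and a rational $\alpha$, whether $\ex(n,H)=n^{\alpha+o(1)}$.
\end{itemize}
The first rests on a system with irrational value, constructed in Section~\ref{sec:irr}. The second uses a theorem of Yashfe~\cite{Yashfe} on limits of entropy functions. Our results do not cover graphs, or uniformities $3$ through $6$.

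\subsection{The Method via an Example}\label{sub:example}

We sketch the connection with domination exponents in a simple case, ignoring for now the need to keep vertices distinct. Consider a $3$-partite $3$-graph with parts $X,Y,Z$ of size $n$ and density $\rho$. Each $x\in X$ has a link, which is a bipartite graph between $Y$ and $Z$. We look for $J$ pairs in $Y$, $J$ pairs in $Z$, and $t$ vertices of $X$, such that each of the $2J$ pairs has a common neighbor in each of the $t$ links.

Take a link of density $\rho$ and a uniformly random edge $(y,z)$ of it. Put $u_y=\log n-\Ent(y)$ and $u_z=\log n-\Ent(z)$, so that
\[
  \log(1/\rho)=u_y+u_z+\MI(y;z).
\]
Let $y'$ be a copy of $y$ that is conditionally independent of $y$ given $z$. The pair $(y,y')$ always has a common neighbor, and
\[
  \Ent(y,y')\ge\Ent(y)+\Ent(y\,|\,z)=2\log n-2u_y-\MI(y;z).
\]
So at least a $2^{-2u_y-\MI(y;z)}$ fraction of the pairs in $Y$ have a common neighbor. The corresponding fraction in $Z$ is at least $2^{-2u_z-\MI(y;z)}$, and the product of the two bounds is $\rho^2$. Thus the link serves a $\rho^{2J}$ fraction of all choices of the $2J$ pairs. Once $n\rho^{2J}\ge t$, some choice is served by $t$ links.

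This threshold has the right exponent. Give each pair $(x,y)$ and $(x,z)$ a label in $\F_q$, and let $xyz$ be an edge when the two labels agree. The density is about $1/q$. Two vertices with a common neighbor in the link of $x$ have the same label with respect to $x$, so the $2J$ pairs impose $2J$ equations on $x$. If $X=\F_q^{2J}$ and the labels are random polynomials in $x$, these equations have boundedly many solutions.

In general the links of our construction are blow-ups of a relation $R$, and the forbidden hypergraph is assembled from gadgets that detect functional dependencies of $R$. The main task is to choose gadgets for which a prescribed complicated relation is exactly optimal among all possible links.

\subsection{Related Work}

Most work on rational exponents concerns the converse problem of realizing a given rational number. This was solved for finite families of graphs by Bukh and Conlon~\cite{BC} and recently for single graphs (see \cite{AB,CJ+}). For hypergraphs, see Fitch~\cite{Fitch} and Liu and Dai~\cite{LD}. The question whether the exponent of a single bipartite graph must be rational is listed as open in~\cite{AB}. The single hypergraphs ``without exponents'' of F\"uredi and Gerbner~\cite{FG}, which extend an example of Frankl and F\"uredi, have integer exponents in the sense used here. We know of no earlier single hypergraph with an irrational exponent. For Tur\'an {\em densities}, which concern non-partite hypergraphs, irrational values were found in~\cite{BT,Pikhurko} and questions of computability are studied in~\cite{LL}.

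Our upper bound uses the conditionally independent copies and pullback distributions of Kopparty and Rossman~\cite{KR}. Abo Khamis, Kolaitis, Ngo and Suciu~\cite{AKNS} developed that method into a correspondence between information inequalities and homomorphism domination. Conlon, Lee and Sidorenko~\cite{CLS} related extremal numbers to inequalities of Sidorenko type. Hypergraphs obtained by giving many vertices the same link were studied by Lee~\cite{Lee} and by Chen, Liu and Ye~\cite{CLY}. In our hypergraphs the links share only some of their vertices, and this is what allows dependencies to be detected. The lower bound uses Bukh's random algebraic method~\cite{Bukh}.

The value of a system of dependencies appears in size bounds for database queries~\cite{GLVV,GT} and, as a guessing number, in network coding~\cite{Riis}. We borrow the passage from a relation to a covering by its translates from index coding~\cite{Riis,AHLSW}. Arbitrarily long sequences of conditional copies, as in Section~\ref{sec:irr}, were used by Mat\'u\v{s}~\cite{Matus} to obtain infinitely many information inequalities.

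\paragraph{Paper Organization.}
Section~\ref{sec:prelims} gives definitions, including that of the forbidden hypergraph. The results are stated in Section~\ref{sec:results}. Section~\ref{sec:coding} contains a coding lemma. The five theorems are proved in Sections~\ref{sec:ub}--\ref{sec:undec}, and Section~\ref{sec:conclusion} lists open problems.

\section{Preliminaries}\label{sec:prelims}

We write $[n]=\{1,\dots,n\}$ and $z_S=(z_i)_{i\in S}$. Random variables take finitely many values, and logarithms are to base $2$ unless stated otherwise.

\subsection{Types and Relations}

Fix $k\ge3$ and a set $I$ of $k-1$ {\em types}. There is one further type, denoted $0$. An {\em $I$-partite hypergraph} has a type in $I$ attached to each vertex, and each of its edges contains one vertex of every type in $I$. We identify it with a {\em relation} $R\subseteq\prod_{i\in I}\Sigma_i$, where $\Sigma_i$ is the set of vertices of type $i$. Its {\em density} is $|R|/\prod_i|\Sigma_i|$. A {\em homomorphism} is a map of vertices that preserves types and edges.

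We use the same language for $k$-graphs with types $\{0\}\cup I$. In such a $k$-graph the link of a vertex of type $0$ is an $I$-partite hypergraph. A {\em typed copy} is the image of an injective homomorphism. In the definition of $\ex(n,H)$, copies are of course not required to respect types.

\subsection{Entropy and Pullbacks}

We write $\Ent$ for entropy and $\MI$ for mutual information, and use their standard properties~\cite{Yeung}. The {\em total correlation} of $z_1,\dots,z_m$ is
\[
  \TC(z_1,\dots,z_m)=\sum_i\Ent(z_i)-\Ent(z_1,\dots,z_m)=\sum_{i\ge2}\MI(z_i;z_1,\dots,z_{i-1}).
\]
It does not increase when variables are dropped, merged, or replaced by functions of themselves. For a distribution $P$ on $\prod_{i\in I}\Sigma_i$, let $\TC(P)$ be the total correlation of its coordinates.

A {\em path} is an $I$-partite hypergraph $T$ formed by a sequence of edges in which consecutive edges share exactly one vertex, called a {\em joint}, and other pairs of edges are disjoint. The {\em pullback} $P_T$ is the following random assignment of values to the vertices of $T$. Sample the first edge from $P$, and then sample each later edge from $P$ conditioned on the value of its joint with the preceding edge. Every edge has distribution $P$, and the two sides of a joint are independent given its value.

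\subsection{Probes and Fans}\label{sub:fans}

\begin{df}[Probe]
A {\em probe} $\pi=(T,r,D)$ consists of a path $T$, a vertex $r$ of $T$ called the {\em root}, and a set $D$ of other vertices of $T$. Its {\em gain} on a distribution $P$ is
\[
  \gain_P(\pi)=\MI(r;D),
\]
computed under $P_T$. The probe is {\em sound} for a relation $R$ if any two homomorphisms $T\to R$ that agree on $D$ also agree at $r$.
\end{df}

Let $\Pi$ be a nonempty finite list of probes, possibly with repetitions. We write $\nu_i$ for the number of its probes whose root has type $i$, and $s(\Pi)$ for the largest number of edges in one of its paths. Given integers $j\ge2$ and $J,t\ge1$, we define a $k$-graph $H(\Pi,j,J,t)$ in four steps.
\begin{enumerate}
\item The {\em gadget} of a probe $(T,r,D)$ consists of $j$ copies of $T$ identified along $D$. Its {\em roots} are the $j$ copies of $r$. Let $L$ be the disjoint union of $J$ gadgets for each probe in $\Pi$.
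\item Take $t$ copies of $L$ identified along their roots, and $t$ new vertices of type $0$, called {\em apexes}. Add the $l$-th apex to every edge of the $l$-th copy. The result is the {\em fan} $F$. Fix one of its edges, $e_0$.
\item For each $i\in I$, add a {\em hub} $h_i$ consisting of $k-1$ new vertices, one of each type other than $i$. Add the edge $h_i\cup\{v\}$ for every vertex $v$ of $F$ of type $i$. Call the result $F^+$.
\item Fix a $k$-element set $e^*$. For each of the $k!$ bijections $e_0\to e^*$, take a copy of $F^+$ and identify its edge $e_0$ with $e^*$ by that bijection. The union of these copies is $H(\Pi,j,J,t)$.
\end{enumerate}
This $k$-graph is $k$-partite, since each copy of $F^+$ can be colored consistently with $e^*$. The last two steps serve only to remove the dependence on types.

\begin{la}\label{la:types}
If a $k$-graph with types $\{0\}\cup I$ contains a copy of $H(\Pi,j,J,t)$, then it contains a typed copy of the fan $F$.
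\end{la}

\begin{proof}
In one of the $k!$ copies of $F^+$, every vertex of $e_0$ is sent to a vertex of its own type. In that copy the image of $h_i$ misses exactly one type, and all vertices of $F$ of type $i$ are sent to that type. One of them lies in $e_0$, so the type is $i$. The apexes must then be sent to type $0$.
\end{proof}

\subsection{Systems of Dependencies}

\begin{df}[Value]
A {\em system} on $m$ variables is a set $\Phi$ of {\em dependencies} $(S,i)$, where $S\subseteq[m]$ and $i\in[m]\setminus S$. A relation $R\subseteq[q]^m$ {\em satisfies} $\Phi$ if, for every $(S,i)\in\Phi$, any two tuples of $R$ that agree on $S$ also agree at $i$. The {\em value} of $\Phi$ is
\[
  \val(\Phi)=\sup\{\log_q|R| : q\ge2,\ \emptyset\ne R\subseteq[q]^m\text{ satisfies }\Phi\}.
\]
\end{df}

We read $(S,i)$ as ``$S$ determines $i$''. We always assume that $m\ge2$ and $\Phi\ne\emptyset$, so that $0\le\val(\Phi)\le m-1$. This loses nothing, because adding variables determined by the empty set does not change the value. If $R$ satisfies $\Phi$, so do its coordinatewise powers. Hence for all large $q$ there is a relation $R\subseteq[q]^m$ that satisfies $\Phi$ and has size $q^{\val(\Phi)-o(1)}$.

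\section{Results}\label{sec:results}

Our first theorem turns an information inequality into an upper bound on a Tur\'an number.

\begin{thm}\label{thm:upper}
Suppose that $\sum_{\pi\in\Pi}\gain_P(\pi)\le\sigma\cdot\TC(P)$ for every distribution $P$. Suppose also that $j\nu_i\le(j-1)\sigma$ for all $i\in I$ and that $J\ge100(k+j\,s(\Pi))$. Then for every $t$,
\[
  \ex\big(n,H(\Pi,j,J,t)\big)\le n^{k-\frac{1}{J(j-1)\sigma}+o(1)}.
\]
\end{thm}

The second turns a family of relations into a lower bound.

\begin{thm}\label{thm:lower}
Let $\ell$ be an integer, and let $\kappa>0$ and $\ell_i\in[1,\ell]$ $(i\in I)$ be real numbers. Suppose that for all large $q$ there is a relation $R_q\subseteq\prod_i\Sigma_i$, with $|\Sigma_i|=q^{\ell_i+o(1)}$ and density $q^{-\kappa+o(1)}$, for which every probe in $\Pi$ is sound. Put $\sigma=\sum_i\nu_i\ell_i/\kappa$. Then
\[
  \ex\big(n,H(\Pi,j,J,t)\big)\ge n^{k-\frac{1}{J(j-1)\sigma}-o(1)}
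\]
for all $t\ge t_0$, where $t_0$ is computable from $k,\Pi,j,J,\ell$.
\end{thm}

The next theorem says that the two bounds can be made to meet at a point that encodes any given system.

\begin{thm}\label{thm:tight}
There is an algorithm which, given $k\ge7$ and a system $\Phi$ on $m$ variables, outputs a $k$-partite $k$-graph $H$ and positive integers $A,B$ such that $\TE(H)$ exists and
\[
  \TE(H)=k-\frac{\kappa}{A\kappa+B},\qquad \kappa=3m-1-\val(\Phi).
\]
\end{thm}

The last two theorems are the consequences announced in the introduction.

\begin{thm}\label{thm:irr}
For every $k\ge7$ and $d\ge2$ there is a $k$-partite $k$-graph $H$ such that $\TE(H)$ exists and is an algebraic number of degree exactly $d$.
\end{thm}

\begin{thm}\label{thm:undec}
Fix $k\ge7$. No algorithm decides, given a $k$-partite $k$-graph $H$ and a rational number $\alpha$, whether $\TE(H)=\alpha$. This holds even under the promise that $\TE(H)$ exists and is at most $\alpha$.
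\end{thm}

\subsection*{Discussion 1. The underlying domination exponent}

Take one gadget for each probe of $\Pi$. For a relation $R$ of density $\rho$, consider the fraction of assignments to the roots that extend to homomorphisms of all the gadgets into $R$. Under the hypotheses of Theorem~\ref{thm:upper}, inequalities (\ref{eq:roots}) and (\ref{eq:total}) below show that this fraction is at least $\rho^{(j-1)\sigma}$. For the relations of Theorem~\ref{thm:lower} it is at most $\rho^{(j-1)\sigma-o(1)}$, since the roots of each gadget must receive equal values. So when both theorems apply with the same $\sigma$, the number $(j-1)\sigma$ is the optimal exponent relating the density of a rooted hypergraph to that of one edge. This is a density form of the parameter of~\cite{KR}, with the non-root vertices quantified existentially.

\subsection*{Discussion 2. The uniformity}

Of the seven types, one holds the apexes and one holds a tuple $x$ of $m$ symbols. Three more implement a shift of the coordinates of $x$, one reads the first coordinate, and the last names a translate of a relation satisfying $\Phi$ that contains $x$. Because of the shift, the number $m$ affects the lengths of the probes but not the uniformity.

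\section{Dependencies and Mutual Information}\label{sec:coding}

The links of an arbitrary hypergraph need not satisfy any exact dependency, so we need a bound that involves only mutual information. It follows from the usual random codebook argument.

\begin{la}\label{la:coding}
Let $\Phi$ be a system on $m$ variables. Let $z_1,\dots,z_m,W$ be random variables such that $\MI(z_i;z_S,W)\ge\tau$ for all $(S,i)\in\Phi$. Then
\[
  \sum_i\Ent(z_i)-\Ent(z_1,\dots,z_m\,|\,W)\ge(m-\val(\Phi))\,\tau.
\]
\end{la}

\begin{proof}
Call the left side $\Lambda$. It is nonnegative, so we may assume $\tau>0$. Fix $0<\eta<\tau/2$. Replace $(z_1,\dots,z_m,W)$ by $N$ independent copies, and write $P$ for probabilities under their law. Call an outcome {\em typical} if $P(z_1,\dots,z_m\,|\,W)\le2^{N(\Lambda+\eta)}\prod_iP(z_i)$ and
\begin{equation}\label{eq:pass}
  P(z_i\,|\,z_S,W)\ge2^{N(\tau-\eta)}P(z_i)
\end{equation}
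for all $(S,i)\in\Phi$. For large $N$, typical outcomes have probability at least $1/2$ by the law of large numbers. Under the product of the laws of $z_1,\dots,z_m,W$, they therefore have probability at least $2^{-N(\Lambda+\eta)-1}$.

Let $q=\lfloor2^{N(\tau-2\eta)}\rfloor$. Sample $W$, and sample $z_i(1),\dots,z_i(q)$ from the law of $z_i$ for each $i$, all independently. Put $(l_1,\dots,l_m)\in[q]^m$ into $R$ if
\begin{itemize}
\item $(z_1(l_1),\dots,z_m(l_m),W)$ is typical, and
\item for every $(S,i)\in\Phi$ and $l\ne l_i$, inequality (\ref{eq:pass}) fails when $z_i(l_i)$ is replaced by $z_i(l)$.
\end{itemize}
Then $R$ satisfies $\Phi$: if two of its tuples agreed on $S$ and differed at $i$, the first condition for one would contradict the second condition for the other. Given $W$ and $z_1(l_1),\dots,z_m(l_m)$, each other sample $z_i(l)$ satisfies (\ref{eq:pass}) with probability at most $2^{-N(\tau-\eta)}$, by Markov's inequality. So the expected size of $R$ is at least
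\[
  q^m\,2^{-N(\Lambda+\eta)-1}\big(1-|\Phi|2^{-N\eta}\big).
\]
Letting $N\to\infty$ gives $\val(\Phi)\ge m-(\Lambda+\eta)/(\tau-2\eta)$. Now let $\eta\to0$.
\end{proof}

\begin{cor}\label{cor:round}
Let $N>0$ and $\eta\ge0$. If $\Ent(z_i)\le N$ for all $i$ and $\Ent(z_i\,|\,z_S)\le\eta N$ for all $(S,i)\in\Phi$, then $\val(\Phi)\ge\Ent(z_1,\dots,z_m)/N-m\eta$.
\end{cor}

\begin{proof}
Take $W_1,\dots,W_m$ independent of each other and of $z_1,\dots,z_m$, with $\Ent(W_i)=N-\Ent(z_i)$. Apply Lemma~\ref{la:coding} to the pairs $(z_i,W_i)$, with $W=(W_1,\dots,W_m)$ and $\tau=(1-\eta)N$. It gives $mN-\Ent(z_1,\dots,z_m)\ge(m-\val(\Phi))(1-\eta)N$.
\end{proof}

\section{Proof of Theorem~\ref{thm:upper} (Upper Bound)}\label{sec:ub}

Let $F$, $F^+$ and $H$ be as in Section~\ref{sub:fans}, and put $c=1/(J(j-1)\sigma)$. Since some $\nu_i\ge1$, we have $\sigma>1$. Hence $c<1/J$ and $c\,(k+j\,s(\Pi))\le0.01$. Throughout this section $n$ is large.

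Let $G$ be an $I$-partite hypergraph. An assignment of vertices of $G$ to the roots of a gadget is {\em flexible} if, for every set $U$ of at most $|V(F)|$ other vertices of $G$, it extends to a typed copy of the gadget that avoids $U$. An assignment to the roots of $L$ is flexible if it is injective and is flexible on every gadget.

\begin{la}\label{la:link}
Let $G\subseteq\prod_{i\in I}A_i$ have density $\rho\ge n^{-c}$, where $n^{0.9}\le|A_i|\le n$. Then at least an $n^{-o(1)}\rho^{1/c}$ fraction of the type-preserving assignments to the roots of $L$ are flexible, uniformly in $G$.
\end{la}

\begin{proof}
Let $P$ be the uniform distribution on the edges of $G$, let $P_i$ be its marginal on $A_i$, and put $u_i=\log|A_i|-\Ent(P_i)\ge0$. Then $\log(1/\rho)=\sum_iu_i+\TC(P)$.

Fix a probe $\pi=(T,r,D)$ whose root has type $i$. Take $j$ samples of $P_T$ that agree on $D$ and are conditionally independent given their values there. Together they form a random homomorphism $\varphi$ from the gadget to $G$. Its values $r^1,\dots,r^j$ at the roots satisfy
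\begin{equation}\label{eq:roots}
  \Ent(r^1,\dots,r^j)\ge\Ent(r)+(j-1)\Ent(r\,|\,D)=j\log|A_i|-\theta_\pi,
\end{equation}
where $\theta_\pi=ju_i+(j-1)\gain_P(\pi)$. By the hypotheses of the theorem,
\begin{equation}\label{eq:total}
  \sum_{\pi\in\Pi}\theta_\pi\le\sum_ij\nu_iu_i+(j-1)\sigma\,\TC(P)\le(j-1)\sigma\log(1/\rho).
\end{equation}

We next show that $(r^1,\dots,r^j)$ is flexible with probability $1-o(1)$. The probability of an outcome $\varphi$ is a quotient. The numerator has one factor for each edge of each copy of $T$. The denominator has one marginal probability for each joint of each copy, and $j-1$ factors equal to the marginal probability of $\varphi|_D$. Divide each factor by the probability of the same values under the uniform distribution on type-preserving maps. This divides the quotient by the uniform probability of $\varphi$, because each vertex of the gadget is counted once in total. Every factor of the numerator becomes $1/\rho$. Every factor of the denominator becomes at least $1/\log n$, except with probability at most $1/\log n$. So with probability $1-o(1)$, the outcome $\varphi$ is at most $n^{0.1}$ times as likely as under the uniform distribution.

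For each inflexible root assignment, fix a set $U$ that witnesses this. A homomorphism extending that assignment is either not injective or sends a non-root vertex into $U$. Such maps form an $O(n^{-0.9})$ fraction of all type-preserving maps. Hence the roots of $\varphi$ are flexible with probability $1-o(1)$.

Let $f_\pi$ be the fraction of root assignments of this gadget that are flexible. The likelihood bound gives $f_\pi\ge n^{-0.1}/2$. Also
\[
  \Ent(r^1,\dots,r^j)\le1+\log\big(f_\pi|A_i|^j\big)+o(\log n),
\]
so (\ref{eq:roots}) gives $f_\pi\ge n^{-o(1)}2^{-\theta_\pi}$. Now choose flexible assignments for the gadgets of $L$ one at a time. Avoiding earlier roots excludes an $O(n^{-0.9})$ fraction of all assignments, which is $o(f_\pi)$. The fraction of flexible assignments for $L$ is therefore at least $n^{-o(1)}\prod_\pi2^{-J\theta_\pi}$, and (\ref{eq:total}) finishes the proof.
\end{proof}

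\begin{la}\label{la:typed}
Fix $\eps>0$. Every $k$-graph with types $\{0\}\cup I$, with $n$ vertices of each type and density $\rho\ge n^{-c+\eps}$, contains a typed copy of $F^+$.
\end{la}

\begin{proof}
We first choose the hubs, losing only a constant factor in density. Let $X$ be the set of vertices of type $0$ and put $\delta=\rho/(2k)$. Call a vertex {\em rich} if its degree is at least $\delta n^{k-1}$. At least $\rho n^k/2$ edges consist of rich vertices.

Independently for each $i\in I$, choose $h_i$ by picking one uniformly random vertex of each type other than $i$. For each rich $v$ of type $i$ such that $h_i\cup\{v\}$ is an edge, put $v$ into $A_i$ with probability $\delta n^{k-1}/\deg(v)$. Then each rich vertex of type $i$ lies in $A_i$ with probability exactly $\delta$. If $E$ is the number of edges in $X\times\prod_iA_i$, the quantity
\[
  E-\frac\rho4\,n\prod_i|A_i|
\]
has expectation at least $\delta^{k-1}\rho n^k/4=\Omega(n^{k-0.01})$. Outcomes in which two hubs meet have probability $O(1/n)$ and contribute $O(n^{k-1})$. Deleting the hub vertices from $X$ and from the sets $A_i$ destroys $O(n^{k-1})$ edges. So we can fix disjoint hubs such that, after this deletion, the displayed quantity is still $\Omega(n^{k-0.01})$. In particular $|A_i|\ge n^{0.9}$ for all $i$.

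For $x\in X$, let $\rho_x$ be the density of its link in $\prod_iA_i$, so that $\sum_x\rho_x\ge n\rho/4$. Let $X'$ be the set of $x$ with $\rho_x\ge\rho/8$. Then $\sum_{x\in X'}\rho_x\ge n\rho/8$, and by convexity
\[
  \sum_{x\in X'}\rho_x^{1/c}\ge n(\rho/8)^{1/c}=\Omega(n^{\eps/c}).
\]
By Lemma~\ref{la:link} and averaging, some assignment to the roots of $L$ is flexible in the links of $t$ different vertices. Extend it one link and one gadget at a time, always avoiding the other vertices already in use. This gives a typed copy of $F$ in $X\times\prod_iA_i$, and the hubs complete it to $F^+$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
Consider a $k$-graph with $n$ vertices and at least $n^{k-c+2\eps}$ edges. Pass to a $k$-partite subgraph with a $k!/k^k$ fraction of the edges, and pad each part to size $n$ with isolated vertices. Fix one of the $k!$ ways to assign the types to the parts. Call an edge $e$ {\em bad} if there is a set $U_e$ of at most $|V(H)|$ vertices outside $e$ that meets every typed copy of $F^+$ in which $e$ plays the role of $e_0$.

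Keep each vertex with probability $1/2$. Retain a bad edge $e$ if all its vertices are kept and no vertex of $U_e$ is kept. The retained edges contain no typed copy of $F^+$, so Lemma~\ref{la:typed} shows that there are at most $2^{k+|V(H)|}n^{k-c+\eps}$ bad edges. Hence some edge is not bad for any assignment of types. Taking it as $e^*$, we find the $k!$ copies of $F^+$ greedily and obtain $H$.
\end{proof}

\section{Proof of Theorem~\ref{thm:lower} (Lower Bound)}\label{sec:lb}

We use B\'ezout's inequality in the following form~\cite{Heintz}: over an algebraically closed field, the common zero set of polynomials of degree at most $D$ in $N$ variables has at most $D^N$ irreducible components.

\begin{la}\label{la:poly}
Let $g_1,\dots,g_N$ be independent uniformly random polynomials of degree at most $D$ in $N$ variables over $\F_q$. With probability at least $1-ND^Nq^{-D-1}$, they have at most $D^N$ common zeros.
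\end{la}

\begin{proof}
Work over the algebraic closure. Let $W$ be a component of positive dimension of the zero set of $g_1,\dots,g_{l-1}$. Some coordinate $\xi$ takes infinitely many values on $W$, so $1,\xi,\dots,\xi^D$ are linearly independent on $W$. Hence $g_l$ vanishes on $W$ with probability at most $q^{-D-1}$. If this happens for no $l$ and no $W$, the dimension drops at every step until the zero set is finite. It then has at most $D^N$ points.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Put $N_i=J(j-1)\nu_i$, $N=\sum_iN_i$, $D=(2N+k)N\ell$ and $t_0=D^N+1$. Choose primes $q_i$ with $|\Sigma_i|\le q_i\le2|\Sigma_i|$, and regard $\Sigma_i$ as a subset of $\F_{q_i}$. Let
\[
  X=\prod_{i\in I}\F_{q_i}^{N_i},\qquad n=|X|=q^{J(j-1)\sigma\kappa+o(1)}\le q^{N\ell+o(1)}.
\]
The vertices of type $0$ are the elements $x=(x_i)_{i\in I}$ of $X$. For each $i\in I$ take $n$ vertices of type $i$. Give each such vertex $y$ an independent uniformly random polynomial $f_y$ of degree at most $D$ on $\F_{q_i}^{N_i}$. Declare $(x,(y_i)_{i\in I})$ to be an edge if
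\[
  \big(f_{y_i}(x_i)\big)_{i\in I}\in R_q.
\]
The expected number of edges is $n^kq^{-\kappa+o(1)}=n^{k-1/(J(j-1)\sigma)+o(1)}$.

Suppose $x$ is an apex of a typed copy of $F$. The map $y\mapsto f_y(x_i)$, for $y$ of type $i$, is a homomorphism from the link of $x$ to $R_q$. By soundness, the roots $y^1,\dots,y^j$ of any gadget with roots of type $i$ satisfy
\[
  (f_{y^l}-f_{y^1})(x_i)=0\qquad(2\le l\le j).
\]
For a fixed injective placement of the roots, this gives $N_i$ independent uniformly random polynomial equations in $x_i$. There are at most $2N$ roots, and so at most $n^{2N}$ placements. By Lemma~\ref{la:poly}, except with probability $n^{2N}q^{-D-1+o(1)}=o(n^{-k})$, every placement admits at most $\prod_iD^{N_i}<t$ apexes. In that case there is no typed copy of $F$, and by Lemma~\ref{la:types} no copy of $H(\Pi,j,J,t)$.

The exceptional outcomes contribute $o(1)$ to the expected number of edges. So some outcome has no copy of $H(\Pi,j,J,t)$ and has the required number of edges on $kn$ vertices. The sizes $n$ obtained from consecutive values of $q$ differ by a factor $n^{o(1)}$, which gives the bound for all $n$.
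\end{proof}

\section{Proof of Theorem~\ref{thm:tight} (Encoding a System of Dependencies)}\label{sec:tight}

Put $\beta=m-\val(\Phi)\in[1,m]$, so that $\kappa=2m-1+\beta\in[2m,3m-1]$. Name six of the types in $I$ as $x,y,a,b,p,w$. If $k>7$, call the remaining types {\em idle}.

\subsection{The Probes}

For a set $C$ of types and a type $z\notin C$, let $(z;C)$ denote the probe whose path is one edge, whose root has type $z$, and whose set $D$ consists of the vertices with types in $C$.

Let $T$ be the path with edges $E_1,E_1',E_2,E_2',\dots,E_{m-1}',E_m$ in which $E_i$ and $E_i'$ share their vertex of type $y$, and $E_i'$ and $E_{i+1}$ share their vertex of type $x$. Write $x_i,y_i,b_i,p_i,w_i$ for the vertices of $E_i$ of the indicated types, and $a_i$ for the vertex of type $a$ in $E_i'$. Put $Z=\{a_i,b_i:i<m\}$. The {\em long probes} are
\[
  \big(T,\ p_i,\ Z\cup\{x_1\}\big)\ \text{ for }i\in[m],\qquad
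  \big(T,\ p_i,\ Z\cup\{w_1\}\cup\{p_l:l\in S\}\big)\ \text{ for }(S,i)\in\Phi.
\]
We arrange probes into $M=m+|\Phi|+3$ {\em blocks}.
\begin{itemize}
\item For each of the three sets $C=\{x,y\}$, $\{x,a\}$, $\{p,y,b\}$, one block consists of the probes $(z;C)$ with $z\in\{x,y,a,b,p,w\}\setminus C$.
\item For each long probe, one block consists of that probe together with $(a;\{x,y\})$, $(b;\{x,y\})$ and $(w;\{x,y\})$.
\end{itemize}
The list $\Pi$ consists of three copies of every block and the one additional probe $(p;\{x\})$. We will verify the hypotheses of Theorems~\ref{thm:upper} and~\ref{thm:lower} with
\[
  \sigma=3M+1/\kappa.
\]

\subsection{The Relations}

Let $R\subseteq\Z_q^m$ satisfy $\Phi$ and have size $q^{\val(\Phi)-o(1)}$. A random choice shows that $\Z_q^m$ is covered by at most $1+(q^m/|R|)\ln(q^m)$ translates of $R$. At least $q^m/|R|$ are needed, so the cover has $q^{\beta+o(1)}$ members. Let $w(\xi)$ be the index of the first translate that contains $\xi$. Every fiber of $w$ satisfies $\Phi$.

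Let $R_q$ consist of the tuples
\[
  x=\xi,\quad y=\zeta,\quad a=\zeta-(\xi_1,\dots,\xi_{m-1}),\quad b=\zeta-(\xi_2,\dots,\xi_m),\quad p=\xi_1,\quad w=w(\xi),
\]
where $\xi\in\Z_q^m$ and $\zeta\in\Z_q^{m-1}$, with arbitrary values in $\Z_q$ at the idle types. The alphabets have exponents
\[
  \ell_x=m,\qquad \ell_y=\ell_a=\ell_b=m-1,\qquad \ell_p=1,\qquad \ell_w=\beta,
\]
and $1$ for the idle types. The density is $q^{-\kappa+o(1)}$.

Each of the three sets $C$ determines $\xi$ and $\zeta$, and $x$ determines $p$, so the one-edge probes are sound. Now take two homomorphisms $T\to R_q$ that agree on $Z$, and write $\partial v$ for the difference of their values at $v$. Agreement at $b_i$ says that $\partial y_i$ consists of the last $m-1$ coordinates of $\partial x_i$. Agreement at $a_i$ says that it consists of the first $m-1$ coordinates of $\partial x_{i+1}$. It follows that $\partial p_i$ is the $i$-th coordinate of $\partial x_1$. This proves soundness of the long probes of the first kind. For those of the second kind, the two values of $x_1$ lie in one fiber of $w$ and agree on $S$, so they agree in coordinate $i$.

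In every block the exponents of the root types add up to $\kappa$. Hence $\sum_i\nu_i\ell_i=3M\kappa+1=\sigma\kappa$, as Theorem~\ref{thm:lower} requires.

\subsection{The Information Inequality}

Let $P$ be any distribution. Discarding the idle coordinates leaves all gains unchanged and does not increase $\TC(P)$, so we may assume that $P$ is the law of six random variables $x,y,a,b,p,w$. Put
\[
  \tau=\MI(p;x,y,a,b,w).
\]
Define the {\em slack} of a block to be $\TC(P)$ minus the sum of the gains of its probes.

By subadditivity of conditional entropy, the block of a set $C$ has slack at least the total correlation of the variables in $C$. In the block of a long probe $\pi$, the three one-edge probes have total gain at most $\TC(x,y,a,b,w)=\TC(P)-\tau$. Moreover $\gain_P(\pi)\le\tau$, because $p_i$ is independent of the rest of $T$ given the other vertices of $E_i$. So this block has slack at least $\tau-\gain_P(\pi)\ge0$.

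Let $\Delta$ be the sum of the $M$ slacks and put $\tau'=\tau-\Delta$. We have shown that
\begin{equation}\label{eq:slack}
  \MI(x;y)+\MI(x;a)+\TC(p,y,b)\le\Delta,\qquad \gain_P(\pi)\ge\tau'\ \text{ for every long probe }\pi.
\end{equation}
In what follows the vertices of $T$ denote their values under $P_T$.

\begin{claim}\label{cl:indep}
For every $S\subseteq[m]$ we have $\sum_{i\in S}\Ent(p_i)-\Ent(p_S\,|\,Z)\le m\Delta$.
\end{claim}

\begin{proof}
Put $W_m=p_m$ and $W_i=(p_i,b_i,a_i,W_{i+1})$ for $i<m$. Data processing through the joints $x_{i+1}$ and $y_i$ gives
\[
  \MI(a_i;W_{i+1})\le\MI(a;x),\qquad \MI(p_i;b_i)+\MI(p_i,b_i;a_i,W_{i+1})\le\TC(p,y,b).
\]
Summed over $i<m$, the left sides add up to the total correlation of the $3m-2$ variables that make up $W_1$. By (\ref{eq:slack}) this is at most $m\Delta$. Now drop the $p_i$ with $i\notin S$ and merge the variables of $Z$.
\end{proof}

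\begin{claim}\label{cl:main}
$\TC(P)\ge\kappa\tau-6m\Delta$.
\end{claim}

\begin{proof}
We bound the four terms of
\begin{equation}\label{eq:four}
  \TC(P)=\TC(x,y,a)+\MI(b;x,y,a)+\MI(p;x,y,a,b)+\MI(w;x,y,a,b,p).
\end{equation}
By Claim~\ref{cl:indep} and the long probes of the first kind,
\[
  \MI(p_2,\dots,p_m;x_1\,|\,Z)\ge\sum_{i=2}^m\big(\Ent(p_i)-\Ent(p_i\,|\,x_1,Z)\big)-m\Delta\ge(m-1)\tau'-m\Delta.
\]
By the chain rule the left side is at most $\MI(a_1,W_2;x_1,b_1)$. The sequence $(x_1,b_1)$, $y_1$, $(x_2,a_1)$, $(a_1,W_2)$ is a Markov chain. So both $\MI(y;x,a)$ and $\MI(y;x,b)$ are at least $(m-1)\tau'-m\Delta$. The first term of (\ref{eq:four}) is at least $\MI(y;x,a)$. The second is at least $\MI(b;y\,|\,x)=\MI(y;x,b)-\MI(x;y)$. Together they contribute at least $2(m-1)\tau'-(2m+1)\Delta$.

The third term is at least $\MI(p_1;x_1,Z)\ge\tau'$, by data processing.

For the fourth, apply Lemma~\ref{la:coding} to $p_1,\dots,p_m$ with $W=(Z,w_1)$. The long probes of the second kind supply its hypothesis. With Claim~\ref{cl:indep} and data processing we get
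\[
  \beta\tau'\le\sum_i\Ent(p_i)-\Ent(p_{[m]}\,|\,Z,w_1)\le m\Delta+\MI(w_1;p_{[m]},Z)\le m\Delta+\MI(w;x,y,a,b,p).
\]
Adding up, $\TC(P)\ge\kappa\tau'-(3m+1)\Delta$. The claim follows because $\tau'=\tau-\Delta$ and $\kappa\le3m-1$.
\end{proof}

Since $\kappa\ge2m$, Claim~\ref{cl:main} gives $\tau\le\TC(P)/\kappa+3\Delta$. The additional probe has gain at most $\tau$, so
\[
  \sum_{\pi\in\Pi}\gain_P(\pi)\le3\big(M\cdot\TC(P)-\Delta\big)+\tau\le\sigma\cdot\TC(P).
\]

\subsection{Choosing the Parameters}

Each block has at most one root of each type, and one block has no root of type $p$. Hence $\nu_i\le3M$ for all $i$. Take $j=9Mm+1$. Then $(j-1)/\kappa\ge3M$, which gives $j\nu_i\le3Mj\le(j-1)\sigma$. Take $J=100(k+2mj)$, and let $t=t_0$ be given by Theorem~\ref{thm:lower} with $\ell=m$. None of these choices requires knowing $\val(\Phi)$, so $H=H(\Pi,j,J,t)$ is computable from $k$ and $\Phi$. Theorems~\ref{thm:upper} and~\ref{thm:lower} give
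\[
  \TE(H)=k-\frac{1}{J(j-1)(3M+1/\kappa)}.
\]
This is the required formula, with $B=J(j-1)$ and $A=3MB$.\qed

\section{Proof of Theorem~\ref{thm:irr} (Irrational Exponents)}\label{sec:irr}

Fix $d\ge2$, and let $\lambda\in(0,1)$ satisfy $\lambda+\lambda^2+\dots+\lambda^d=1$. By a theorem of Brauer~\cite{Brauer}, the polynomial $z^d-z^{d-1}-\dots-1$ is irreducible over $\mathbb{Q}$, and all its roots other than $1/\lambda$ lie in the open unit disc. So $\lambda$ has degree $d$, and
\begin{equation}\label{eq:factor}
  z+z^2+\dots+z^d-1=(z-\lambda)\,g(z),
\end{equation}
where $g$ has no zero in the closed unit disc. The formula of Theorem~\ref{thm:tight} is an invertible fractional linear function of $\val(\Phi)$ with rational coefficients. It therefore suffices to find a system whose value is an integer minus $\lambda$.

\subsection{The System}

We define vector spaces $V_N$ over $\F_2$, each equipped with a nilpotent operator $A$. Put $V_N=0$ for $N\le0$, and
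\[
  V_N=V_{N-1}\oplus\dots\oplus V_{N-d}\oplus J_N\qquad(N\ge1),
\]
where $J_N$ is a single nilpotent Jordan block of dimension $N$. By induction, $AV_N\cong V_{N-1}$ as spaces with an operator. The dimensions $v_N$ have generating function $z/\big((1-z)^2(1-z-\dots-z^d)\big)$. Hence $v_{N-1}/v_N\to\lambda$ and $N=o(v_N)$. Write $V=V_N$, and fix an injective linear map
\[
  \iota:AV\oplus A^2V\oplus\dots\oplus A^dV\to V
\]
that commutes with $A$. Its image has codimension $N$.

A {\em quadruple} is a tuple $(x,y,a,b)\in V^4$ with $a=y-x$ and $b=y-Ax$. Linear maps that commute with $A$ act entrywise on quadruples. Let $X=(x_1,\dots,x_{d+1})$ and $Y=(y_1,\dots,y_{d+1})$ range over $V^{d+1}$, and let $s$ range over a complement of $AV$ in $V$. Consider the following functions of $(X,Y,s)$, which will be our variables.
\begin{itemize}
\item The entries of the quadruples $Q_i=(x_i,y_i,y_i-x_i,y_i-Ax_i)$, for $1\le i\le d+1$.
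\item The entries of $A^lQ_i$ for $1\le l\le i\le d$, and those of $Q_0=\iota(AQ_1,A^2Q_2,\dots,A^dQ_d)$.
\item The entries of $D_i=Q_{d+1}-Q_i$, for $0\le i\le d$.
\item Some $d-1$ functions of $X$ which, together with the $x$-entry of $Q_0$, determine $x_1,\dots,x_d$, and likewise $d-1$ functions of $Y$ for the $y$-entries.
\item The two variables $s$ and $s+Ax_1$.
\end{itemize}
The $x$-entry of $Q_0$ is a linear function of $(x_1,\dots,x_d)$ whose fibers have size $2^{(d-1)v_N+N}$. So the functions in the fourth item can be chosen such that every variable takes at most $2^{v_N+N}$ values.

The list of variables does not depend on $N$. Let $\Psi$ be the set of all dependencies among them that hold for every $N\ge1$. For an integer $K$ to be chosen below, let $\Phi$ consist of $K$ copies of $\Psi$ that share the variable $s$ and are otherwise disjoint. Letting $s$ and the $K$ copies of $(X,Y)$ vary freely gives
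\begin{equation}\label{eq:vallower}
  \val(\Phi)\ge\lim_{N\to\infty}\frac{2(d+1)Kv_N+v_N-v_{N-1}}{v_N+N}=2(d+1)K+1-\lambda.
\end{equation}

\subsection{The Matching Upper Bound}

Now take a random tuple supported on an arbitrary relation over $[q]$ that satisfies $\Psi$. We measure entropy in base $q$, so that every variable has entropy at most $1$. We keep the names of the variables, although only their dependencies remain available. Put
\[
  \eps=2(d+1)-\Ent(X,Y\,|\,s)\ge0.
\]
Implied constants below depend only on $d$.

\begin{la}\label{la:rigid}
$\Ent(s)\le1-\lambda+O(\eps)$.
\end{la}

\begin{proof}
Form the Markov chain $X^0,Y^1,X^1,Y^2,X^2,\dots$ in which each of the pairs $(X^{n-1},Y^n)$ and $(X^n,Y^n)$ has the law of $(X,Y)$. Let $Q=(x,y,a,b)$ be one of the quadruples in our list. By $\Psi$, its entry $x$ is a function of $X$, its entry $y$ is a function of $Y$, and $a,b$ are functions of $(x,y)$. So we can define
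\[
  x^n=x(X^n),\qquad y^n=y(Y^n),\qquad a^n=a(x^{n-1},y^n),\qquad b^n=b(x^n,y^n).
\]
Put $Z^n=(a^1,b^1,\dots,a^n,b^n)$ and
\[
  \rho_n(Q)=\Ent(x^0\,|\,Z^n)\in[0,1].
\]
In the linear model $\rho_n(Q_1)$ is the normalized rank of $A^n$. We show that these numbers still obey the recurrence satisfied by the ranks, up to an error $O((n+1)\eps)$. For several quadruples, define $\rho_n(Q,Q',\dots)$ in the same way after grouping corresponding entries.

\medskip\noindent{\em Step 1: additivity.}
Call a family of $f$ quadruples {\em free} if its $x$-entries together with some $d+1-f$ further variables determine $X$, and likewise for the $y$-entries and $Y$. Both $\Ent(X\,|\,Y)$ and $\Ent(Y\,|\,X)$ are at least $d+1-\eps$. So the $x$-entries of a free family have entropy at least $f-\eps$ given $Y$, and its $y$-entries have entropy at least $f-\eps$ given $X$.

The {\em history} of a quadruple is $(x^0,y^1,x^1,\dots,y^n,x^n)$. It determines $Z^n$ and has entropy at most $2n+1$. By the Markov property, the $f$ histories of a free family have joint entropy at least $(2n+1)(f-\eps)$. Their total correlation is thus at most $(2n+1)\eps$, and so is the total correlation of the $f$ pairs $(x^0,Z^n)$. Since $\rho_n=\Ent(x^0,Z^n)-\Ent(Z^n)$, subadditivity gives
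\begin{equation}\label{eq:add}
  0\le\sum_{Q\text{ in the family}}\rho_n(Q)-\rho_n(\text{the family})\le(2n+1)\eps.
\end{equation}
The families $(Q_1,\dots,Q_d)$, $(Q_i,D_i)$ and $(Q_{d+1},D_i)$ are free for $0\le i\le d$. For $i=0$ this uses the fourth item in the list of variables. Inequality (\ref{eq:add}) also holds for $(AQ_1,\dots,A^dQ_d)$, whose histories are functions of those of $Q_1,\dots,Q_d$ respectively.

The families $(Q_i,D_i)$ and $(Q_{d+1},D_i)$ determine each other entry by entry, so they have the same $\rho_n$. The same is true of $Q_0$ and $(AQ_1,\dots,A^dQ_d)$. Writing $r_n=\rho_n(Q_{d+1})$, we conclude that
\begin{equation}\label{eq:same}
  \rho_n(Q_i)=r_n+O((n+1)\eps)\quad(0\le i\le d),\qquad \rho_n(Q_0)=\sum_{i=1}^d\rho_n(A^iQ_i)+O((n+1)\eps).
\end{equation}

\medskip\noindent{\em Step 2: the shift.}
Let $Q=A^lQ_i=(x,y,a,b)$ with $0\le l<i\le d$, and write $AQ=(\bar x,\bar y,\bar a,\bar b)$. We claim that
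\begin{equation}\label{eq:shift}
  0\le\rho_n(AQ)-\rho_{n+1}(Q)\le2(n+1)\eps.
\end{equation}
In every quadruple, each of the pairs $(x,b)$, $(y,a)$ and $(x,a)$ determines $(x,y)$. Since $\Ent(x_i,y_i)\ge2-\eps$, both $\MI(x;b)$ and $\MI(y;a)$ are at most $\eps$ when $l=0$. By data processing the same holds for $l>0$. The chain rule and the Markov property give
\[
  \MI(x^n;Z^n)\le\MI(x;b)+\MI(y^n;a^n,Z^{n-1})\le\MI(x;b)+\MI(y;a)+\MI(x^{n-1};Z^{n-1}),
\]
and hence $\MI(x^n;Z^n)\le2n\eps$.

Given $b$, the variables $y$ and $\bar x$ determine each other. So given $(a^1,b^1)$, the variables $x^0$ and $\bar x^1$ determine each other, and $\rho_{n+1}(Q)=\Ent(\bar x^1\,|\,Z^{n+1})$. Let $\bar Z=(\bar a^2,\bar b^2,\dots,\bar a^{n+1},\bar b^{n+1})$, which is a function of $Z^{n+1}$. By stationarity, $\rho_n(AQ)=\Ent(\bar x^1\,|\,\bar Z)$. Working backwards along the chain shows that $\bar x^1$ is a function of $x^{n+1}$ and $\bar Z$. The difference in (\ref{eq:shift}) therefore equals
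\[
  \MI(\bar x^1;Z^{n+1}\,|\,\bar Z)\le\MI(x^{n+1};Z^{n+1}\,|\,\bar Z)\le\MI(x^{n+1};Z^{n+1})\le2(n+1)\eps.
\]

\medskip\noindent{\em Step 3: solving the recurrence.}
By (\ref{eq:same}) and (\ref{eq:shift}),
\[
  e_n:=r_{n+1}+\dots+r_{n+d}-r_n=O((n+1)\eps).
\]
Put $t_n=r_{n+1}-\lambda r_n$. By (\ref{eq:factor}), the sequence $(e_n)$ is obtained from the bounded sequence $(t_n)$ by applying the polynomial $g$ in the shift operator. The Taylor coefficients $c_n$ of $1/g$ decay exponentially, so $t_0=\sum_nc_ne_n=O(\eps)$. Since $r_0=\Ent(x_{d+1})\in[1-\eps,1]$, we get $r_1=\lambda+O(\eps)$. Using (\ref{eq:same}) and (\ref{eq:shift}) once more,
\[
  \Ent(Ax_1)=\rho_0(AQ_1)=\lambda+O(\eps).
\]
Finally, the single variable $s+Ax_1$ determines both $s$ and $Ax_1$, and $\MI(s;Ax_1)\le\MI(s;X,Y)\le\eps$. Hence $1\ge\Ent(s)+\Ent(Ax_1)-\eps$, which proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:irr}]
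Let $K$ be a positive integer that is at least the implied constant in Lemma~\ref{la:rigid}. Let $R$ be a relation over $[q]$ that satisfies $\Phi$, and take a uniformly random tuple of $R$. Let $\eps_1,\dots,\eps_K$ be the values of $\eps$ in the $K$ copies of $\Psi$. The tuple is determined by $s$ and the $K$ copies of $(X,Y)$, so
\[
  \log_q|R|\le\Ent(s)+\sum_{l=1}^K\big(2(d+1)-\eps_l\big)\le1-\lambda+K\min_l\eps_l+2(d+1)K-\sum_l\eps_l.
\]
This is at most $2(d+1)K+1-\lambda$, so equality holds in (\ref{eq:vallower}). Now apply Theorem~\ref{thm:tight}.
\end{proof}

\section{Proof of Theorem~\ref{thm:undec} (Undecidability)}\label{sec:undec}

Let $E$ be a finite set. A function $h$ on the subsets of $E$ is {\em almost entropic} if it is a pointwise limit of functions $S\mapsto\Ent(\xi_S)$, where $(\xi_e)_{e\in E}$ are random variables. These functions form a closed convex cone~\cite{Yeung}. We use the following result.

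\begin{thm}[Yashfe~\cite{Yashfe}]\label{thm:yashfe}
No algorithm decides, given a finite set $E$ and an integer-valued function $h$ on its subsets, whether $h$ is almost entropic.
\end{thm}

We may assume that $h(\emptyset)=0$ and $0\le h(S)\le h(E)$ for all $S$, since otherwise $h$ is not almost entropic. For each nonempty $S\subseteq E$, introduce a set $U_S$ of $h(S)$ variables and a set $V_S$ of $h(E)-h(S)$ variables. Let $\Phi_h$ say, for every such $S$, that
\begin{itemize}
\item $U_S$ and $\bigcup_{e\in S}U_{\{e\}}$ determine each other, and
\item $U_S\cup V_S$ determines all the variables.
\end{itemize}
The second condition gives $\val(\Phi_h)\le h(E)$.

\begin{la}\label{la:aent}
$\val(\Phi_h)=h(E)$ if and only if $h$ is almost entropic.
\end{la}

\begin{proof}
Suppose that $R$ satisfies $\Phi_h$ and $\log_q|R|\ge h(E)-\eta$. Take a uniformly random tuple of $R$ and measure entropy in base $q$. Then
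\[
  h(S)\ge\Ent(U_S)\ge\log_q|R|-\Ent(V_S)\ge h(S)-\eta.
\]
So the entropy function of $(U_{\{e\}})_{e\in E}$ is within $\eta$ of $h$. If $\eta$ can be arbitrarily small, then $h$ is almost entropic.

Conversely, fix $\eta>0$ and suppose that $|\Ent(\xi_S)-h(S)|<\eta$ for all $S$. Take $N$ independent copies of $\xi$. Let $\Omega$ be the set of outcomes whose restriction to each $S$ has probability between $2^{-N(h(S)+\eta)}$ and $2^{-N(h(S)-\eta)}$. For large $N$ this set has probability at least $1/2$, so $|\Omega|\ge2^{N(h(E)-\eta)-1}$. Its projection to $S$ has at most $2^{N(h(S)+\eta)}$ elements, and each fiber of that projection has at most $2^{N(h(E)-h(S)+2\eta)}$ elements.

Number the elements of each projection and of each fiber, starting from $0$. A uniformly random element of $\Omega$ then has two numbers for each $S$. Write them in base $2^N$. Let $U_S$ be the last $h(S)$ digits of the first, and let $V_S$ be the last $h(E)-h(S)$ digits of the second. The discarded digits have entropy $O(\eta N)$, where implied constants depend only on $E$. So every variable has entropy at most $N$, every dependency of $\Phi_h$ holds up to conditional entropy $O(\eta N)$, and the joint entropy is at least $N(h(E)-O(\eta))$. Corollary~\ref{cor:round} and $\eta\to0$ give $\val(\Phi_h)\ge h(E)$.
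\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:undec}]
Given $h$, apply Theorem~\ref{thm:tight} to $\Phi_h$ to obtain $H$, $A$ and $B$. Let $\alpha$ be the rational number obtained by substituting $h(E)$ for $\val(\Phi_h)$ in the formula for $\TE(H)$. That formula is strictly increasing in the value. By Lemma~\ref{la:aent} we have $\TE(H)\le\alpha$, with equality exactly when $h$ is almost entropic. An algorithm deciding equality would contradict Theorem~\ref{thm:yashfe}.
\end{proof}

\section{Conclusion}\label{sec:conclusion}

The main remaining question is how far the uniformity can be lowered. Theorems~\ref{thm:upper} and~\ref{thm:lower} hold for all $k\ge3$, and only the encoding in Section~\ref{sec:tight} needs $k\ge7$. For graphs the links have no internal structure, so a single bipartite graph with an irrational exponent would require a different mechanism. It would also be interesting to describe the set of all Tur\'an exponents of single $k$-graphs. Finally, Theorem~\ref{thm:undec} concerns exact values, and we do not know whether Tur\'an exponents can be approximated to any given precision. By Theorem~\ref{thm:tight}, an algorithm that did so for $7$-graphs would approximate the value of every system of functional dependencies.

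\end{document}
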